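\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[theorem]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\vf}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\sr}{\mathsf r}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{Complete $G_2$-holonomy metrics of Tian--Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete $7$-manifolds with holonomy $G_2$ whose end converges, at an explicit exponential rate, to a finite quotient of a nilmanifold domain wall of Gibbons, L\"u, Pope and Stelle. Their volume grows like $r^{8/5}$. We also construct compact manifolds with holonomy $G_2$ which collapse to an interval and have such spaces as bubbles.
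\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the Tian--Yau spaces have counterparts with holonomy $G_2$: complete manifolds whose end is fibered by collapsing infranilmanifolds. We also show that these spaces occur in degenerations of compact $G_2$-manifolds.

\subsection{Background}

The Calabi ansatz is a Ricci-flat K\"ahler metric with one complete and one singular end. Tian and Yau \cite{TY} showed that, over an anticanonical divisor of a Fano manifold, the singular end can be replaced by a compact piece. The resulting spaces have fractional volume growth. They describe the ends of Calabi--Yau manifolds which collapse to an interval \cite{HSVZ,SZ1}. The construction has since been extended to singular divisors \cite{CL,Amp}, again by solving a complex Monge--Amp\`ere equation.

Gibbons, L\"u, Pope and Stelle \cite{GLPS} found analogues of the Calabi ansatz with holonomy $G_2$ and $\mathrm{Spin}(7)$, known as domain walls; see also \cite{AS,MS}. We recall the one used here. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$ and sums run over the three such permutations. Given positive integers $b=(b_1,b_2,b_3)$, let $Y$ be the principal $T^3$-bundle over $T^3=\R^3/\Z^3$ with connection forms $\vt_i$ of period $2\pi$ satisfying $d\vt_i=-2\pi b_i\,dx_j\wedge dx_k$. This is a compact quotient of the free $2$-step nilpotent group on three generators. For $\e>0$ put
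\begin{equation}\label{e:model}
\theta_i=\e\vt_i,\qquad a_i=2\pi\e b_i,\qquad V_i=1+a_iz .
\end{equation}
The \emph{model space} $\cN=\cN_{b,\e}$ is $Y\times\{z>0\}$ with the torsion-free $G_2$-structure
\begin{equation}\label{e:phi}
\vf_V=\sum V_jV_k\,dz\wedge dx_i\wedge\theta_i+V_1V_2V_3\,dx_1\wedge dx_2\wedge dx_3-\sum dx_i\wedge\theta_j\wedge\theta_k .
\end{equation}
Its metric is
\begin{equation}\label{e:metric}
g_V=V_1V_2V_3\,dz^2+\sum V_jV_k\,dx_i^2+\sum V_i^{-1}\theta_i^2 .
\end{equation}
For $b_1=b_2=b_3$ this is the metric of \cite{GLPS}. If it is continued to negative $z$, it becomes singular at finite distance. As $z\to+\infty$ the distance $r$ is comparable to $z^{5/2}$. The base torus expands like $r^{2/5}$, the fiber torus shrinks like $r^{-1/5}$, and the volume of a ball grows like $r^{8/5}$.

\begin{definition}
Let $\delta>0$ and let a finite group $\Gamma_0$ act freely on $Y$, preserving $\vf_V$. A complete $G_2$-manifold $(M,\vf)$ is \emph{$\delta$-asymptotic to $\cN/\Gamma_0$} if the complement of a compact set in $M$ can be identified with $\{z>z_0\}/\Gamma_0$ so that
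\[
|\nabla^m(\vf-\vf_V)|_{g_V}=O(e^{-\delta z^{3/2}})\quad\text{for all } m\ge0 .
\]
\end{definition}

The resolution of the singular end of a domain wall is already discussed in \cite{GLPS}. To our knowledge it has remained open whether any domain wall with exceptional holonomy is the end of a complete manifold. The complete non-compact manifolds with holonomy $G_2$ that we know of have volume growth $r^7$ \cite{BS,Joyce}, $r^6$ \cite{FHN} or $r$ \cite{KN}. The main difficulty is that no scalar equation is available.

\subsection{Main results}

Our first theorem answers this question affirmatively.

\begin{theorem}\label{t:main}
Let $b_1,b_2,b_3\in\{4,8\}$. There is a $7$-manifold $M_b$ with the following property. For every sufficiently small $\e>0$, it carries a torsion-free $G_2$-structure whose metric is complete, has holonomy exactly $G_2$, and is $\delta$-asymptotic to $\cN_{b,\e}/\Z_2^2$ for every
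\begin{equation}\label{e:delta0}
0<\delta<\delta_0\equiv\frac{4\pi}{3}\min_i\sqrt{a_i}.
\end{equation}
In particular, $\Vol(B_r)$ is comparable to $r^{8/5}$, the curvature is $O(r^{-2})$, and the tangent cone at infinity is a half line.
\end{theorem}

\begin{remark}
The four unordered triples $b$ give four different manifolds. Indeed, the maximal nilpotent normal subgroup of the fundamental group at infinity is $\pi_1(Y)$, and $H_1(Y;\Z)=\Z^3\oplus\bigoplus\Z/b_i$.
\end{remark}

\begin{remark}
We do not treat the other exceptional domain walls of \cite{GLPS}, whose cross sections are torus bundles over $T^4$. For these the singular loci used in Section \ref{s:approx} would intersect.
\end{remark}

The second theorem is a $G_2$ version of the collapsing results of \cite{HSVZ,SZ1}.

\begin{theorem}\label{t:compact}
Let $M$ be one of the spaces of Theorem \ref{t:main} with $b=(8,8,8)$. There are a compact $7$-manifold and metrics $g_T$ on it, $T\gg1$, with holonomy $G_2$, such that the following hold as $T\to\infty$.
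\begin{enumerate}
\item Rescaled to unit diameter, $g_T$ converges to $[0,1]$. The renormalized limit measure is a multiple of $\min(t,1-t)^{3/5}dt$.
\item Over compact subsets of $(0,1)\setminus\{\frac12\}$ the collapse has bounded curvature, with fiber $Y/\Z_2^2$.
\item Over each endpoint, $g_T$ has $M$ as a smooth pointed limit.
\end{enumerate}
\end{theorem}

The analysis at infinity rests on the idea behind the Liouville theorem of Sun and Zhang \cite{SZ2} for asymptotically Calabi spaces. One expands a solution along the collapsing fiber. The nonzero modes decay at a definite exponential rate, the zero mode solves an explicit ODE, and a Bochner formula turns information at infinity into a global statement. On $\cN$, a harmonic function $u(z)e^{2\pi\sqrt{-1}\,n\cdot x}$ satisfies $u''=4\pi^2(\sum n_i^2V_i)u$. This is the Bessel type equation of \cite{SZ2} in complex dimension three, and it explains the value of $\delta_0$. We apply the idea to the nonlinear torsion-free equation, with a weighted energy estimate in place of special functions. The exponential rate is what allows the gluing in Theorem \ref{t:compact}.

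The compact part of $M_b$ is made from three copies of $T^3$ times an Atiyah--Hitchin manifold, with three different collapsing circles. Gluing Atiyah--Hitchin manifolds into Gibbons--Hawking spaces goes back to Sen \cite{Sen}, and was carried out in dimension four in \cite{Foscolo,SS,Salm}. Our ansatz is the diagonal case of that of Madsen and Swann \cite{MS}. The finite group is of the kind used in \cite{Joyce,KN}, and the perturbation argument adapts Joyce's theorem on $\mathrm{Spin}(7)$-structures \cite[\S13.6]{Joyce}.

Here is the plan. Section \ref{s:sep} sets up the separation of variables. Sections \ref{s:nonzero} and \ref{s:zero} show that a small square integrable torsion-free perturbation of the model converges to it exponentially, after a change of the coordinate $z$. Section \ref{s:approx} builds approximate solutions, and Section \ref{s:proofs} proves both theorems. Appendix \ref{s:app} contains the perturbation theorem.

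We use the following conventions.
\begin{itemize}
\item Wedge signs are mostly omitted, and $dx_{jk}=dx_j\wedge dx_k$.
\item A $4$-form $\Phi$ on an $8$-manifold is \emph{admissible} if it defines a $\mathrm{Spin}(7)$-structure. If it is also closed, then it is parallel and its metric is Ricci-flat. For a $G_2$-structure $\vf$, the form $ds\wedge\vf+*\vf$ is admissible.
\item $\Theta$ is the smooth equivariant retraction of a neighborhood of the admissible forms onto them \cite[\S10.5]{Joyce}. Anti-self-dual forms are tangent to the set of admissible forms. Hence for small anti-self-dual $\eta$ and small $\xi$,
\begin{gather}
\Theta(\Phi+\eta)=\Phi+\eta-F(\eta),\qquad F(\eta)=O(|\eta|^2),\label{e:F}\\
|\Phi+\xi-\Theta(\Phi+\xi)|\le C(|\xi^+|+|\xi|^2).\label{e:dist}
\end{gather}
Here $F$ is a fixed smooth $\mathrm{Spin}(7)$-equivariant map and $\xi^+$ is the self-dual part of $\xi$.
\end{itemize}

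\section{Separation of variables and ODE reduction}\label{s:sep}

Formula \eqref{e:phi} defines a $G_2$-structure for any positive functions $V_i$ and any $1$-forms $\theta_i$ which complete $dz,dx_i$ to a coframe. Indeed, put
\begin{equation}\label{e:frame}
e^0=(V_1V_2V_3)^{1/2}dz,\qquad e^i=(V_jV_k)^{1/2}dx_i,\qquad f^i=V_i^{-1/2}\theta_i .
\end{equation}
With $\omega=\sum e^if^i$ and $\Omega=\prod(e^i+\sqrt{-1}f^i)$ we have $\vf_V=e^0\omega+\operatorname{Re}\Omega$. So the metric is \eqref{e:metric}, and the dual form is $\psi_V=\frac12\omega^2-e^0\operatorname{Im}\Omega$. We write $\Phi_V=ds\,\vf_V+\psi_V$.

More generally, for functions $W_i,U,H_i$ of $(x,z)$ consider
\begin{equation}\label{e:general}
\begin{aligned}
\vf'&=\sum W_i\,dz\,dx_i\,\theta_i+U\,dx_{123}-\sum dx_i\,\theta_j\theta_k,\\
\psi'&=-\sum V_i\,dx_{jk}\,\theta_j\theta_k-\sum H_i\,dz\,dx_{jk}\,\theta_i+dz\,\theta_1\theta_2\theta_3 .
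\end{aligned}
\end{equation}
These are $\vf_V$ and $\psi_V$ when $W_i=V_jV_k$ and $U=H_i=V_1V_2V_3$. Let $*_i$ be the Euclidean Hodge star in the oriented coordinates $(z,x_j,x_k)$.

\begin{lemma}\label{l:closed}
Suppose that $V_i$ depends only on $(z,x_j,x_k)$ and that $d\theta_i=-*_idV_i$. Then
\begin{align*}
d\vf'&=\Big(\p_zU-\sum W_i\,\p_zV_i\Big)dz\,dx_{123}+\sum d(W_i-V_j-V_k)\,dz\,dx_i\,\theta_i,\\
d\psi'&=\sum\p_i(H_i-V_jV_k)\,dz\,dx_{123}\,\theta_i .
\end{align*}
\end{lemma}

\begin{proof}
We have $d\theta_i=-\p_zV_i\,dx_{jk}-\p_jV_i\,dx_k\,dz-\p_kV_i\,dz\,dx_j$. In $d\vf'$, the terms without any $\theta$ give the first summand. The coefficient of $\theta_i$ is
\[
dW_i\,dz\,dx_i+dx_j\,d\theta_k-dx_k\,d\theta_j=(dW_i-\p_jV_k\,dx_j-\p_kV_j\,dx_k)\,dz\,dx_i .
\]
In $d\psi'$, the coefficient of $\theta_j\theta_k$ is $-dV_i\,dx_{jk}-dz\,d\theta_i=0$. The coefficient of $\theta_i$ is
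\[
-dH_i\,dz\,dx_{jk}-V_j\,dx_{ki}\,d\theta_k+V_k\,dx_{ij}\,d\theta_j=(\p_iH_i-V_j\p_iV_k-V_k\p_iV_j)\,dz\,dx_{123}.
\]
There are no other terms, since the base has dimension four.
\end{proof}

In particular the model \eqref{e:model} is torsion-free. If we keep its forms $\theta_i$ but let the $V_i$ be arbitrary positive functions of $z$, the same computation gives
\begin{equation}\label{e:ode}
d\psi_V=\sum\Big(a_i-\frac{dV_i}{dz}\Big)dz\,dx_{jk}\,\theta_j\theta_k .
\end{equation}

From here to the end of Section \ref{s:zero} we work on a fixed model $\cN$, or on $\cN\times S^1$ with tensors independent of the circle coordinate $s$. The connection coefficients of the coframe \eqref{e:frame} depend only on $z$ and are $O(z^{-5/2})$. Moreover $|\nabla^m\Rm|=O(z^{-5(m+2)/2})$.

For a tensor $\xi$, let $\bar\xi$ be obtained by averaging its coefficients in this coframe over each slice $Y_z=Y\times\{z\}$. We call $\bar\xi$ the \emph{zero mode} and write $\xi^\perp=\xi-\bar\xi$. The frame fields tangent to $Y_z$ are divergence free, and the normalized measure on $Y_z$ is independent of $z$. Therefore averaging commutes with $\nabla$, $d$ and $*$. On each slice it is an orthogonal projection in $L^2$.

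\begin{lemma}\label{l:gap}
Let $\lambda(z)=4\pi^2\min_iV_i/(V_1V_2V_3)$. If $z$ is large and $\bar\xi=0$, then
\[
\lambda(z)^{1/2}\|\xi\|_{L^2(Y_z)}\le\|\nabla\xi\|_{L^2(Y_z)}+Cz^{-5/2}\|\xi\|_{L^2(Y_z)} .
\]
\end{lemma}

\begin{proof}
Decompose functions on $Y_z$ by their weight $m\in\Z^3$ under the fiber torus. For $m\ne0$ the vertical derivatives alone show that the eigenvalues of $-\Delta$ are at least $\e^{-2}\sum m_i^2V_i$, which exceeds $\lambda(z)$ for large $z$. For $m=0$ the eigenfunctions are $e^{2\pi\sqrt{-1}\,n\cdot x}$, with eigenvalues $4\pi^2\sum n_i^2/(V_jV_k)$. So $\lambda(z)$ is the first positive eigenvalue. Apply this to each coefficient of $\xi$. The connection coefficients account for the last term.
\end{proof}

We call a tensor \emph{negligible} if it and all its covariant derivatives are $O(e^{-\delta z^{3/2}})$ for every $\delta<\delta_0$. This property is preserved by integration in $z$ from $+\infty$, and by multiplication with tensors whose derivatives grow polynomially.

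\section{The case of nonzero mode: exponential decay}\label{s:nonzero}

Let $\tau_0$ be the constant in Lemma \ref{l:local}.

\begin{proposition}\label{p:nonzero}
Let $\eta$ be a smooth $s$-independent anti-self-dual $4$-form on $\{z>z_0\}\subset\cN\times S^1$. Suppose that
\begin{equation}\label{e:eta}
d\eta=dF(\eta),\qquad|\eta|\le\tau_0,\qquad\eta\in L^2 .
\end{equation}
Then $|\nabla^m\eta|=o(z^{-2-5m/2})$ for all $m\ge0$, and $\eta^\perp$ is negligible.
\end{proposition}

\begin{proof}
The slice $Y_z$ has diameter $O(z)$. So for small $c$, a ball of radius $cz^{5/2}$ centered on $Y_z$ has volume comparable to $z^4$. The mean of $|\eta|^2$ over this ball is $o(z^{-4})$, and Lemma \ref{l:local}(2) gives the first claim.

Put $\xi=\eta^\perp$. Since $F(\bar\eta)$ equals its own zero mode, $d\xi=\big(dF(\eta)-dF(\bar\eta)\big)^\perp$. Since $\Phi_V$ is parallel,
\[
|\nabla(F(\eta)-F(\bar\eta))|\le C|\eta||\nabla\xi|+C|\nabla\bar\eta||\xi| .
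\]
Hence, as $z\to\infty$,
\begin{equation}\label{e:small}
\|d\xi\|_{L^2(Y_z)}\le o(1)\big(\|\nabla\xi\|_{L^2(Y_z)}+z^{-5/2}\|\xi\|_{L^2(Y_z)}\big).
\end{equation}

Let $f(z)$ be Lipschitz with compact support in $\{z\ge z_1\}$. Anti-self-duality gives $|d^*(f\xi)|=|d(f\xi)|$ and $2|df\wedge\xi|^2=|df|^2|\xi|^2$. So the Weitzenb\"ock formula yields, in $L^2(\cN\times S^1)$,
\[
\|\nabla(f\xi)\|\le\big\||df|\,\xi\big\|+\sqrt2\,\|f\,d\xi\|+C\|z^{-5/2}f\xi\| .
\]
Insert \eqref{e:small} and Lemma \ref{l:gap}, and note that $\lambda^{1/2}$ is comparable to $z^{-1}$. For any $\tau>0$ we obtain, if $z_1$ is large,
\begin{equation}\label{e:agmon}
\|\lambda^{1/2}f\xi\|\le(1+\tau)\big\||df|\,\xi\big\| .
\end{equation}
Because $\xi\in L^2$, a cutoff shows that \eqref{e:agmon} also holds when $f$ is constant for large $z$.

Let $\delta<\delta_0$. Then
\[
\frac{|d(\delta z^{3/2})|}{\lambda^{1/2}}=\frac{3\delta z^{1/2}}{4\pi\min_iV_i^{1/2}}\le\frac\delta{\delta_0}.
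\]
Choose $\tau$ with $(1+\tau)\delta<\delta_0$. Take $f=\chi\min(e^{\delta z^{3/2}},L)$, where $\chi$ rises from $0$ to $1$ on $[z_1,z_1+1]$. The part of the right side of \eqref{e:agmon} which does not involve $d\chi$ can be absorbed on the left. Letting $L\to\infty$ gives $\lambda^{1/2}e^{\delta z^{3/2}}\xi\in L^2$.

Finally, all derivatives of $\xi$ are bounded, and unit balls have volume at least a negative power of $z$. Interpolation on these balls, with the fibers unwrapped, gives pointwise bounds for each derivative with an arbitrarily small loss in $\delta$.
\end{proof}

\section{The case of zero mode: asymptotics of the $G_2$-structure}\label{s:zero}

Suppose that $\Gamma_0=\Z_2^2$ acts on $Y$, and that for each $i$ one of its elements preserves $dx_i,\theta_i$ and changes the signs of $dx_j,\theta_j,dx_k,\theta_k$.

\begin{proposition}\label{p:zero}
Let $\vf$ be a $\Gamma_0$-invariant torsion-free $G_2$-structure on $\{z>z_0\}\subset\cN$. Suppose that $\vf-\vf_V=o(z^{-2})$, that all its derivatives are bounded, and that $\vf^\perp$ is negligible. Then, after a change of coordinate $\tilde z=z+o(1)$, the form $\vf$ differs from the model by a negligible form.
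\end{proposition}

\begin{proof}
The zero mode $\bar\vf$ is closed and $\Gamma_0$-invariant. The invariant monomials of degree three are the $dz\,dx_i\,\theta_i$ and the eight products with one factor from each pair $\{dx_i,\theta_i\}$. Write
\[
\bar\vf=\sum W_i(z)\,dz\,dx_i\,\theta_i+\gamma(z),
\]
where $\gamma$ is a combination of these eight products. Closedness gives $\p_z\gamma=\sum a_iW_i\,dx_{123}$. So the other seven coefficients of $\gamma$ are constant.

The forms $dx_{jk}\theta_i$, $dx_i\theta_j\theta_k$ and $\theta_1\theta_2\theta_3$ have norms comparable to $z^{-3/2}$, $1$ and $z^{3/2}$. Since $\bar\vf-\vf_V=o(z^{-2})$, the seven constants are those of $\vf_V$. Thus $\bar\vf$ has the shape of $\vf'$ in \eqref{e:general}, with
\[
W_i=V_jV_k(1+o(z^{-2})),\qquad U=V_1V_2V_3(1+o(z^{-2})).
\]

Put $\mu=(W_1W_2W_3/U^2)^{1/3}=1+o(z^{-2})$. Define $\tilde z$ by $d\tilde z=\mu\,dz$ and $\tilde z-z\to0$, and set $\tilde V_i=\mu U/W_i$. Then $W_i\,dz=\tilde V_j\tilde V_k\,d\tilde z$ and $U=\tilde V_1\tilde V_2\tilde V_3$. In other words, $\bar\vf$ is \eqref{e:phi} with $(\tilde z,\tilde V_i)$ in place of $(z,V_i)$. Also $\tilde V_i-(1+a_i\tilde z)\to0$.

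Since $\vf$ is coclosed and $\vf-\bar\vf$ is negligible, $d*_{\bar\vf}\bar\vf$ is negligible. By \eqref{e:ode}, so is $d\tilde V_i/d\tilde z-a_i$. Integrating from infinity, we find that $\tilde V_i-(1+a_i\tilde z)$ is negligible.
\end{proof}

\section{Approximate solutions with prescribed asymptotics}\label{s:approx}

We construct two blocks at once: a \emph{cap} for Theorem \ref{t:main}, and a \emph{neck} for Theorem \ref{t:compact}. Constants in this section are independent of $\e$.

\subsection{Four-dimensional pieces}

For $q\in\Z$, let $P(q)$ be the circle bundle over $\R^3\setminus\{0\}$ with a connection $\vt^0$, pulled back from $S^2$, such that $d\vt^0=-*d(q/2\rho)$. Here $\rho=|\xi|$ for $\xi\in\R^3$. We call $q$ the degree. Where $1+q/2\rho>0$, the Gibbons--Hawking forms
\begin{equation}\label{e:GH}
\omega_a=\vt^0\wedge d\xi_a+\Big(1+\frac q{2\rho}\Big)*d\xi_a,\qquad a=1,2,3,
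\end{equation}
define a hyperk\"ahler structure. We use three complete hyperk\"ahler $4$-manifolds $A_q$; see \cite{AH,GM} and the accounts in \cite{Foscolo,SS}.
\begin{itemize}
\item $A_1$ is the Taub--NUT space, the smooth completion of \eqref{e:GH} for $q=1$.
\item $A_{-4}$ is the Atiyah--Hitchin manifold and $A_{-2}$ is its double cover, suitably scaled. For these $q$ there is an involution $\iota$ of $P(q)$ which covers $\xi\mapsto-\xi$ and reverses $\vt^0$. Outside a compact set, $A_q$ is $P(q)|_{\{\rho>\rho_1\}}/\iota$. Its K\"ahler forms differ from \eqref{e:GH} by $O(e^{-c\rho})$, with all derivatives.
\end{itemize}

\subsection{The base and the circle bundles}

Let $B=T^3\times\R$, and let $B_i=T^2\times\R$ be its quotient with coordinates $(z,x_j,x_k)$. The involutions
\[
\sigma_i:(x_i,x_j,x_k,z)\mapsto(x_i,-x_j,\tfrac12-x_k,-z)
\]
generate a group $\Gamma\cong\Z_2^3$, which acts on $B$ and on each $B_i$. Let $\Gamma_0$ be the subgroup preserving $z$. The element $\sigma_i\sigma_j$ translates $x_k$ by $\frac12$, and $\sigma_1\sigma_2\sigma_3$ translates every $x_i$ by $\frac12$. So among the nontrivial elements only the $\sigma_i$ have fixed points in $B$.

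A block is specified by a group $G$, finite sets $S_i\subset B_i\cap\{z=0\}$, and integers $q_i$.

\smallskip
\noindent\textbf{Cap.} $G=\Gamma$ and $q_i=-b_i/2\in\{-2,-4\}$. The set $S_i=\{x_j\in\{0,\frac12\},\ x_k=\pm\frac14,\ z=0\}$ is the fixed set of $\sigma_i$ in $B_i$. The group $\langle\sigma_j,\sigma_k\rangle$ acts simply transitively on it.

\smallskip
\noindent\textbf{Neck.} $G=\Gamma_0$ and $q_i=1$. The set $S_i$ consists of four generic $\Gamma_0$-orbits, so it has $16$ points.
\smallskip

In both cases the preimages of $S_1,S_2,S_3$ in $B$ are pairwise disjoint circles. Let $B^\circ$ be their complement, on which $G$ acts freely. Let $\rho$ be the minimum of $1$ and the distance to the circles.

Separation of variables on $B_i$ solves $\Delta h_i=-2\pi q_i\sum_{p\in S_i}\delta_p$ by
\[
h_i=\kappa_i|z|+\sum_{p\in S_i}\ \sum_{n\in\Z^2\setminus0}\frac{q_i}{2|n|}e^{-2\pi|n||z|}e^{2\pi\sqrt{-1}\,n\cdot(x-p)},\qquad\kappa_i=-\pi q_i|S_i| .
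\]
Thus $\kappa_i=2\pi b_i$ for the cap and $\kappa_i=-16\pi$ for the neck. The function $h_i$ is $G$-invariant and even in $z$. Near a point of $S_i$ it equals $q_i/2\rho$ plus a smooth function.

We call a circle bundle over $B_i\setminus S_i$ \emph{equivariant} if the action of $G$ lifts to it, and an element reverses the fibers exactly when it contains the factor $\sigma_i$. A connection is \emph{invariant} if it is preserved up to the corresponding sign.

\begin{lemma}\label{l:bundle}
For each block there is an equivariant circle bundle $P_i\to B_i\setminus S_i$ with an invariant connection $\vt_i$ such that $d\vt_i=-*_idh_i$. Moreover:
\begin{enumerate}
\item For the cap, $(P_i,\sigma_i)\cong(P(q_i),\iota)$ near each point of $S_i$. Each element of $\langle\sigma_j,\sigma_k\rangle$ acts trivially on the fibers over its fixed points.
\item The neck bundle over $\{\mp z>0\}$ is $\Gamma_0$-equivariantly isomorphic to the cap bundle with $b_i=8$ over $\{\pm z>0\}$, both being regarded as bundles over $T^2$.
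\end{enumerate}
\end{lemma}

\begin{proof}
For the cap, consider
\[
\pi_i=\pm(\sin2\pi x_j,\ \cos2\pi x_k,\ z\cos2\pi x_j\sin2\pi x_k):B_i\to\R^3 .
\]
It is invariant under $\sigma_j$ and $\sigma_k$, and odd under $\sigma_i$. It vanishes exactly on $S_i$ and is a local diffeomorphism there. Since $\sigma_j$ and $\sigma_k$ preserve the orientation of $B_i$, we can choose the sign so that $\pi_i$ preserves orientation at all four points. Let $P_i=\pi_i^*P(q_i)$, with $\sigma_i$ acting through $\iota$. Then (1) holds.

The curvature of any connection on $P_i$ has the same periods as $-*_idh_i$ on small spheres around $S_i$. Both classes are $\sigma_j$-invariant, so for each of them the period on $T^2\times\{1\}$ is half the sum of the periods on the spheres. Hence the classes agree, and there is a connection with curvature $-*_idh_i$. Average it over $G$.

For the neck, note that $\Sigma=T^2/\Gamma_0$ is homeomorphic to $\R P^2$. The only nontrivial element with fixed points on $T^2$ is $\sigma_j\sigma_k$. So by (1), the cap bundles over $\{\pm z>0\}$ descend to circle bundles on $\Sigma$ twisted by the orientation character. Such bundles are classified by their Euler class with twisted integer coefficients. For $b_i=8$ their Euler numbers are $\mp2$.

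The complement of four points in $\Sigma\times\R$ is homotopy equivalent to the wedge of $\Sigma$ and four $2$-spheres. So it carries a twisted circle bundle with Euler number $-2$ on $\Sigma\times\{-1\}$ and degree $1$ at each puncture. Its Euler number on $\Sigma\times\{1\}$ is then $2$. Let $P_i$ be its pullback, with an equivariant smooth structure. Then (2) holds. The periods agree with those of $-*_idh_i$, and we obtain $\vt_i$ as before.
\end{proof}

Let $\mathcal P\to B^\circ$ be the fiber product of the three bundles. Put
\[
\theta_i=\e\vt_i,\qquad V_i=1+\e h_i,\qquad s\in S^1=\R/2\pi\e\Z .
\]
Over $\{\pm z\ge1\}$, identify the slices by parallel transport in $z$. Then $\vt_i=\vt_i^\pm+O(e^{-2\pi|z|})$, where $\vt_i^\pm$ is independent of $z$ and $d\vt_i^\pm=\mp\kappa_i\,dx_{jk}$. Let $\Phi^\pm$ be the form $\Phi_V$ built from $\e\vt_i^\pm$ and $1+\e\kappa_i|z|$. It is closed by Lemma \ref{l:closed}. For the cap, $\Phi^+$ is the model structure on $\cN_{b,\e}\times S^1$, and $\Gamma_0$ acts as in Section \ref{s:zero}.

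\subsection{The closed forms}

We will fill in $\mathcal P/G$ along each orbit of circles by a piece of $A_{q_i}\times T^3$. The \emph{block} is the part $|z|\le3\e^{-1/2}$ of the resulting $7$-manifold. On it put $\sr=c\max(\rho,\rho_1\e)$, extended as a constant over the compact parts of the $A_{q_i}$. Here $c$ is a small constant.

\begin{proposition}\label{p:approx}
For small $\e$ there is a closed $s$-independent $4$-form $\Psi$ on the product of the block with $S^1$, equal to $\Phi^\pm$ for $\pm z\ge2\e^{-1/2}$, with the following properties. The admissible form $\Phi=\Theta(\Psi)$ satisfies the bounds \eqref{e:geometry} with uniform constants, and balls of radius $\sr$ have volume at least $C^{-1}\e^8$. The error $E=\Psi-\Phi$ satisfies, as $\e\to0$,
\begin{equation}\label{e:error}
\sup\sr^m|\nabla^mE|=o(1)\quad(m\ge0),\qquad\|E\|_{L^2}=o(\e^4).
\end{equation}
\end{proposition}

\begin{proof}
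The first three steps give an $L^2$ error $O(\e^4)$, which is exactly borderline for Proposition \ref{p:perturb}. The fourth step removes its leading term.

\smallskip
\noindent\emph{Step 1: a closed form on $\mathcal P\times S^1$.} Choose smooth even functions $\ell_i(z)$ which vanish for $|z|\le\frac12$ and equal $\kappa_i|z|$ for $|z|\ge1$. Set
\[
u=\ell_1\ell_2\ell_3+\int_{-\infty}^z\sum\ell_j\ell_k\,\p_z(h_i-\ell_i)\,dz .
\]
The integrand is smooth on $B$, odd in $z$, and decays exponentially. So $u$ is smooth and $G$-invariant, and $u-\ell_1\ell_2\ell_3$ decays exponentially at both ends. In \eqref{e:general} take
\begin{align*}
W_i&=1+\e(h_j+h_k)+\e^2\ell_j\ell_k,\\
U&=1+\e\sum h_i+\e^2\sum h_jh_k+\e^3u,\\
H_i&=V_jV_k+\e h_i(1+\e\ell_j)(1+\e\ell_k).
\end{align*}
Then $\p_zU=\sum W_i\p_zV_i$. Also $W_i-V_j-V_k$ depends only on $z$, and $H_i-V_jV_k$ is independent of $x_i$. By Lemma \ref{l:closed}, $\Phi'=ds\,\vf'+\psi'$ is closed on all of $\mathcal P\times S^1$. It is $G$-invariant.

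Let $w=\rho^{-1}e^{-|z|}$. The circles have codimension three, so $w\in L^2(B)$. At most one $h_i$ is singular along each circle. Hence, in the coframe $ds,dz,dx_i,\theta_i$,
\begin{equation}\label{e:Q}
\Phi'-\Phi_V=\e^2Q+O(\e^3w),\qquad|Q|\le Cw,
\end{equation}
where
\[
Q=\sum(\ell_j\ell_k-h_jh_k)\,ds\,dz\,dx_i\,\theta_i-\sum h_i(\ell_j+\ell_k-h_j-h_k)\,dz\,dx_{jk}\,\theta_i .
\]
The coefficients of $Q$ do not depend on $\e$. Each derivative in \eqref{e:Q} costs a factor $\rho^{-1}$.

Call $\{\rho\ge2\e^{3/4},\ |z|\le\e^{-1/2}\}$ the \emph{bulk}. There $V_i=1+O(\e^{1/4})$, and the structure functions of the coframe \eqref{e:frame} have $m$-th derivatives $O(\e\rho^{-2-m})$.

\smallskip
\noindent\emph{Step 2: the ends.} The closed form $\Phi'-\Phi^\pm$ has coefficients $O(e^{-|z|})$, with all derivatives. Integrating in $z$ from $\pm\infty$ gives a primitive with the same decay. Cut off this primitive in $\e^{-1/2}\le|z|\le2\e^{-1/2}$. The resulting closed form interpolates between $\Phi'$ and $\Phi^\pm$. In this region it differs from $\Phi^\pm$ by less than any power of $\e$.

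\smallskip
\noindent\emph{Step 3: the circles.} Consider a small fixed tube around the circle over $p\in S_i$. We use the coordinates $x_i$ and $\xi=(z,x_j,x_k)-p$.

Trivialize $P_j$ and $P_k$ over the circle, and extend the trivializations by radial parallel transport. Then $\theta_j=dy_j+\e\alpha_j$ and $\theta_k=dy_k+\e\alpha_k$, where $y_j,y_k$ have period $2\pi\e$ and $\alpha_j,\alpha_k$ are smooth $1$-forms on the tube. The form $d\vt_i-d\vt^0$ extends smoothly over $\xi=0$. So after a gauge transformation, $\theta_i=\theta^0+\e\alpha_i$ with $\theta^0=\e\vt^0$ and $\alpha_i$ smooth. For the cap, Lemma \ref{l:bundle}(1) lets us make these choices equivariantly. Then $\sigma_i$ acts as $\iota$ and fixes $x_i,y_j,y_k$.

Let $\Phi_{GH}$ be the form $\Phi_V$ built from $(1+\e q_i/2\rho,1,1)$ and $(\theta^0,dy_j,dy_k)$. Put $(t_1,t_2,t_3)=(x_i,-y_k,y_j)$. Expanding \eqref{e:general} gives
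\begin{equation}\label{e:product}
\Phi_{GH}=ds\Big(\sum dt_a\,\omega_a-dt_{123}\Big)+\tfrac12\omega_1^2-(dt_{23}\,\omega_1+dt_{31}\,\omega_2+dt_{12}\,\omega_3),
\end{equation}
where the $\omega_a$ are the forms \eqref{e:GH} with lengths scaled by $\e$. Using instead the K\"ahler forms of $A_{q_i}$, scaled in the same way, \eqref{e:product} defines a closed admissible form $\Phi_A$ on $A_{q_i}\times T^3\times S^1$. Radial integration from infinity gives $\Phi_A=\Phi_{GH}+d\gamma_A$, with $\gamma_A$ exponentially small in $\rho/\e$.

Next consider the closed form $\Phi'-\Phi_{GH}$ on the punctured tube. Expand it in monomials in $d\xi_a,dx_i,dy_j,dy_k,ds,\theta^0$. It is a sum of terms of two kinds, with functions $f$ that are smooth on the tube uniformly in $\e$:
\begin{itemize}
\item $\e f$ times a monomial containing at least one $d\xi_a$;
\item $\e^2\rho^{-1}f$ times a monomial containing at least two $d\xi_a$.
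\end{itemize}
To see this, note that $h_i$ occurs only in $W_j,W_k,U,V_i,H_1,H_2,H_3$. In \eqref{e:general} each of these multiplies at least two of $dz,dx_j,dx_k$. The only monomial in \eqref{e:general} containing none of these three is $dx_i\theta_j\theta_k$, and every term of $dx_i(\theta_j\theta_k-dy_jdy_k)$ contains some $d\xi_a$.

Let $m_t$ be the lift of $\xi\mapsto t\xi$ which preserves $\theta^0,x_i,y_j,y_k,s$, and let $R$ be the horizontal lift of $\rho\p_\rho$. By the above, $m_t^*(\Phi'-\Phi_{GH})=O(t)$ as $t\to0$, locally uniformly with derivatives. Hence
\[
\Phi'-\Phi_{GH}=d\gamma,\qquad\gamma=\int_0^1m_t^*\big(R\lrcorner(\Phi'-\Phi_{GH})\big)\frac{dt}t .
\]
For $\rho\ge\e^{3/4}$ this gives $|\nabla^m\gamma|\le C_m\e\rho^{1-m}$.

Let $\chi(\rho)$ rise from $0$ to $1$ on $[\e^{3/4},2\e^{3/4}]$. The closed form
\[
\Phi_{GH}+d\big(\chi\gamma+(1-\chi)\gamma_A\big)
\]
interpolates between $\Phi_A$ and $\Phi'$. For the cap it is $\sigma_i$-invariant, so it descends to the quotient. In the transition region it is within $O(\e)$ of $\Phi_{GH}$, with all scale-invariant derivatives. This region has volume $O(\e^{4+9/4})$. So it contributes $O(\e^{4+1/8})$ to $\|E\|_{L^2}$.

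\smallskip
\noindent\emph{Step 4: the leading error.} Regard $Q$ as a $4$-form on the flat manifold $B\times T^4$ with coefficients in $L^2(B)$, by treating $\theta_1,\theta_2,\theta_3,ds$ as a parallel orthonormal coframe on $T^4$. Write $d_0$ for the exterior derivative there. We claim that the forms $(d_0\beta)^+$, with $\beta$ a $3$-form with coefficients in $C_c^\infty(B^\circ)$, are dense among the self-dual forms with coefficients in $L^2(B)$.

Let $\zeta$ be self-dual and orthogonal to all of them. There are cutoff functions vanishing near the circles, equal to $1$ for $\rho\ge t$, whose gradients have $L^2$ norm $O(t^{1/2})$. So $\zeta$ is weakly coclosed across the circles. Being self-dual, it is also closed. Its coefficients are therefore $L^2$ harmonic functions on $T^3\times\R$. Each Fourier mode of such a function is affine in $z$ or a combination of $e^{\pm2\pi|n|z}$, so it vanishes. This proves the claim.

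Given $\tau>0$, choose $\beta$ with $\|(Q+d_0\beta)^+\|_{L^2(B)}<\tau$. By averaging we may take it $G$-invariant. For small $\e$ it is supported in the bulk, and on $\mathcal P\times S^1$ we have $d\beta=d_0\beta+O(\e)$. Let $\Psi$ be the closed form of Steps 1--3 plus $\e^2d\beta$.

In the bulk, the Hodge star of $\Phi_V$ differs from the flat one by $O(\e^{1/4})$, and $\e^2w\le\e^{5/4}$. So \eqref{e:dist} and \eqref{e:Q} give
\[
|E|\le C\e^2|(Q+d_0\beta)^+|+C_\beta\,\e^{9/4}w .
\]
The fibers over $B$ have volume $O(\e^4)$. Together with Steps 2 and 3, this yields
\[
\|E\|_{L^2}\le(C\tau+C_\beta\e^{1/8})\e^4 .
\]

In every region, $\Psi$ is within $C_{\beta,m}\e$ of one of the admissible forms $\Phi_V$, $\Phi^\pm$, $\Phi_{GH}$, $\Phi_A$, in the $C^m$ norm at scale $\sr$. These forms satisfy \eqref{e:geometry}, and their balls of radius $\sr$ have volume at least $C^{-1}\e^4\sr^4$. Letting $\tau$ tend to $0$ sufficiently slowly with $\e$ completes the proof.
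\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

We first record how to return from eight dimensions to seven.

\begin{lemma}\label{l:bochner}
Let $\tilde\Phi$ be a closed admissible $s$-independent form on $M\times S^1$, with $M$ connected. Suppose that its metric is complete with at most quadratic volume growth, and that $|\p_s|$ is bounded. Then $\p_s$ is parallel. The form $|\p_s|^{-1}\p_s\lrcorner\tilde\Phi$ descends to a torsion-free $G_2$-structure on $M$, whose metric is the quotient metric.
\end{lemma}

\begin{proof}
The metric is Ricci-flat and $\p_s$ is a Killing field. So Bochner's formula gives $\Delta|\p_s|^2=2|\nabla\p_s|^2$. On a complete manifold with at most quadratic volume growth, bounded subharmonic functions are constant \cite{CY}. Hence $\p_s$ is parallel. The stated $3$-form is then parallel and basic, and it is a $G_2$-form on $\p_s^\perp$.
\end{proof}

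\begin{proof}[Proof of Theorem \ref{t:main}]
Extend the cap block by the model end to get $M_b$. Since $\sigma_1$ exchanges the two signs of $z$, there is a single end, namely $\{z\gg0\}/\Gamma_0$. Put $\Psi=\Phi^+$ there, so that $E$ has compact support. Extend $\sr$ continuously as a constant multiple of $1+a_1z$.

On the end, $|\nabla^m\Rm|\le C_m(\e V_1^{-5/2})^{m+2}$, and balls of radius $\sr$ have volume at least $C^{-1}\e^4V_1^{5/2}$. So by Proposition \ref{p:approx}, Proposition \ref{p:perturb} applies to $M_b\times S^1$ with $v=C^{-1}\e^8$ when $\e$ is small. It gives an $s$-independent $\eta\in L^2$ with $|\eta|\le\tau_0$ such that $\tilde\Phi=\Theta(\Phi+\eta)$ is closed.

The new metric is uniformly equivalent to the old one. So it is complete with volume growth $r^{8/5}$, and Lemma \ref{l:bochner} applies. On the end, $\eta$ satisfies \eqref{e:eta}. By Proposition \ref{p:nonzero} it tends to zero, so the constant $|\p_s|$ equals $1$. Thus $\vf=\p_s\lrcorner\tilde\Phi$ is a complete torsion-free $G_2$-structure on $M_b$.

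Proposition \ref{p:nonzero} also shows that $\vf-\vf_V=o(z^{-2})$, with bounded derivatives. It shows further that $\vf$ differs by a negligible form from $\p_s\lrcorner\Theta(\Phi_V+\bar\eta)$, whose coefficients depend only on $z$. So $\vf^\perp$ is negligible. Proposition \ref{p:zero} now gives the asserted asymptotics.

It remains to determine the holonomy. If the restricted holonomy is smaller than $G_2$, then the universal cover has a nonzero parallel vector field \cite{Bryant}. In that case every tangent space contains a vector $X\ne0$ with $\Rm(X,\cdot)=0$.

Write the model metric as $dr^2+\sum\mathsf a_i^2dx_i^2+\sum\mathsf b_i^2\theta_i^2$. Up to constant factors, $\mathsf a_i$ and $\mathsf b_i$ are asymptotic to $r^{2/5}$ and $r^{-1/5}$, with derivatives. On $\p_r^\perp$ the operator $\Rm(\cdot,\p_r)\p_r$ has eigenvalues
\[
-\mathsf a_i''/\mathsf a_i\sim\tfrac6{25}r^{-2},\qquad-\mathsf b_i''/\mathsf b_i\sim-\tfrac6{25}r^{-2}.
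\]
Let $X=X_0\p_r+X'$ with $X'\perp\p_r$, and let $e\perp\p_r$ be a unit vector. Then
\[
|\Rm(X,\p_r)\p_r|\ge cr^{-2}|X'|,\qquad|\Rm(X,e)\p_r|\ge r^{-2}(c|X_0|-C|X'|).
\]
Hence $|\Rm(X,\cdot)|\ge c'r^{-2}|X|$ for large $r$. This inequality survives a negligible perturbation. So the holonomy is $G_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:compact}]
Here $\e$ is fixed, and $a=16\pi\e$. The end of $M$ has two descriptions, by $z>0$ and by $z<0$, with $V_i=V=1+a|z|$. Take two copies of $M$. Use the first description on one copy. Use the second on the other, translated so that $V=1+a(2T-z)$.

Put $N=1+aT$ and
\[
\e'=\e N^{-3/2},\qquad z'=N^{1/2}(z-T),\qquad s'=s/N,\qquad V'=V/N=1-16\pi\e'|z'| .
\]
By \eqref{e:general}, the two model forms become $N^4\Phi^-$ and $N^4\Phi^+$, where $\Phi^\mp$ belong to the neck block with parameter $\e'$.

The bundles match by Lemma \ref{l:bundle}(2), and so do the connections. Indeed, two invariant connections on $P_i$ over $T^2$ with the same curvature differ by a closed $\sigma_j\sigma_k$-invariant $1$-form. This form is exact, because $\sigma_j\sigma_k$ acts as $-1$ on $H^1(T^2)$. So they are equivariantly gauge equivalent.

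On the end of $M\times S^1$, the form $ds\,\vf+*\vf$ differs from the model by a closed negligible form. It has a negligible primitive, obtained by integration from infinity. On each copy, cut off this primitive where the original coordinate satisfies $T/3\le|z|\le T/2$. Then join the copies by the neck block, with lengths scaled by $N$. The neck occupies $|z-T|\le CT^{1/4}$.

We obtain a compact $7$-manifold, independent of $T$, and a closed form $\Psi$ on its product with a circle of length $2\pi N\e'$. Take $\sr$ comparable to $V$ on the two ends, constant on the compact parts of the copies of $M$, and equal to $N$ times the function of Proposition \ref{p:approx} on the neck. Then \eqref{e:geometry} holds uniformly in $T$. Since $N\e'\to0$, all balls of radius $\sr$ have volume at least $v=C^{-1}(N\e')^8$.

On the neck, $E=\Psi-\Theta(\Psi)$ has $L^2$ norm $o(v^{1/2})$ by \eqref{e:error}. In the two cutoff regions it is $O(e^{-cT^{3/2}})$ with all derivatives, while $v$ and the total volume are comparable to powers of $T$. Elsewhere $E=0$. Proposition \ref{p:perturb} and Lemma \ref{l:bochner} therefore give torsion-free $G_2$-structures, with metrics $g_T$. By Lemma \ref{l:local}(2), the corrections satisfy $\sup\sr^m|\nabla^m\eta|\to0$ for all $m$. This proves (3).

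The slices have diameter $O(T)$, while the total length is comparable to $T^{5/2}$. In the model the arc length is $V^{3/2}dz$ and the volume element is a multiple of $V^3dz$. This proves (1). For (2), apply Lemma \ref{l:local}(2) on balls of radius $cT^{5/2}$, where $E$ is zero or exponentially small.

Finally, by (3) and the previous proof, for large $T$ there is a point at which $X\mapsto\Rm(X,\cdot)$ is injective. So $g_T$ has holonomy $G_2$.
\end{proof}

\appendix

\section{Some estimates for $\mathrm{Spin}(7)$-structures}\label{s:app}

We prove a version of \cite[Theorem 13.6.1]{Joyce} which allows non-compact manifolds and collapsing. The injectivity radius is replaced by the volume of balls at the curvature scale. Let $\Phi$ be a smooth admissible form. We consider the bounds
\begin{equation}\label{e:geometry}
\sr^{m+2}|\nabla^m\Rm|+\sr^m|\nabla^m\Phi|\le K_m\qquad(m\ge0).
\end{equation}
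The constants $c,C,C_m$ below depend only on the $K_m$. The $C^m$ and H\"older norms are made scale invariant using $\sr$. H\"older seminorms are defined by parallel transport along geodesics.

\begin{lemma}\label{l:local}
There is an absolute constant $\tau_0>0$ such that the following holds. Suppose that \eqref{e:geometry} holds, with $\sr$ constant, on a relatively compact ball $D=B(x,\sr)$. Let $\eta\in L^2(D)$ be an anti-self-dual $4$-form, and put $I=\Vol(D)^{-1/2}\|\eta\|_{L^2(D)}$.
\begin{enumerate}
\item If $d\eta=d\xi$ weakly, then $\|\eta\|_{C^{1/2}(B(x,c\sr))}\le C(I+\|\xi\|_{C^{1/2}(D)})$.
\item If $|\eta|\le\tau_0$ and $d\eta=dE+dF(\eta)$ weakly, with $E$ smooth, then $\eta$ is smooth near $x$. If also $\|E\|_{C^{m+1}(D)}\le1$, then $\sr^m|\nabla^m\eta|(x)\le C_m(I+\|E\|_{C^{m+1}(D)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale so that $\sr=1$. For small $t$, the map $\exp_x$ is a local diffeomorphism on $B_{3t}\subset T_xD$. The pulled back structure is close to the Euclidean one, with bounded derivatives.

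We bound the multiplicity of $\exp_x$ as in \cite{CGT}. Suppose a point has $n$ preimages in $B_t$. Lifting paths of length at most $2t$ shows that every point of $B(x,t)$ has at least $n$ preimages in $B_{3t}$. Hence $n\Vol B(x,t)\le C$, and volume comparison gives $n\le C/\Vol(D)$. So the pullback of $\eta$ has norm at most $CI$ in $L^2(B_t)$. We now work on $B_t$.

An anti-self-dual form satisfies $(dd^*+d^*d)\eta=(1-*)d^*d\eta$. In (1) the right side equals $(1-*)d^*d\xi$, so (1) is the interior Schauder estimate.

The same identity shows that $d$ has injective symbol on anti-self-dual forms. So for compactly supported anti-self-dual $\zeta$ and $2\le p\le16$,
\[
\|\zeta\|_{L^p}\le C_0(\|d\zeta\|_{W^{-1,p}}+\|\zeta\|_{W^{-1,p}}).
\]
After rescaling $B_t$ to unit size, $C_0$ is absolute. Apply this to cutoffs of the difference quotients of $\eta$ in a $\mathrm{Spin}(7)$-frame. The difference quotients of $F(\eta)$ are bounded by an absolute multiple of $\tau_0$ times those of $\eta$, so they can be absorbed. This gives the interior estimate $\|\eta\|_{W^{1,p}}\le C(\|\eta\|_{L^p}+\|E\|_{C^1})$.

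Iterating with the Sobolev embedding from $p=2$ to $p=16$ bounds $\eta$ in $C^{1/2}$. The equation is then a first order linear system for $\eta$ with injective symbol and H\"older coefficients. Schauder bootstrapping gives (2).
\end{proof}

\begin{proposition}\label{p:perturb}
Let $\Phi$ be an admissible form on an $8$-manifold, with complete metric. Let $\sr$ be a positive $\frac1{10}$-Lipschitz function for which \eqref{e:geometry} holds, and suppose that $\Vol B(x,\sr(x))\ge v>0$ for all $x$. Let $E$ be a smooth $4$-form with $d(\Phi+E)=0$, and put
\[
\nu=\sup(|E|+\sr|\nabla E|)+v^{-1/2}\|E\|_{L^2}.
\]
If $\nu\le c$, then there is a smooth anti-self-dual form $\eta$ such that $\Theta(\Phi+\eta)$ is closed and
\[
\sup|\eta|+v^{-1/2}\|\eta\|_{L^2}\le C\nu .
\]
It is invariant under every diffeomorphism which preserves $\Phi$ and $E$.
\end{proposition}

\begin{proof}
For a $4$-form $\xi\in L^2$, let $\xi'$ be its orthogonal projection to the closure of $d^*\Omega_c^5$. Put $\mathcal T\xi=\xi'-*\xi'$. Both $\xi-\xi'$ and $*\xi'$ are weakly closed. Hence $\mathcal T\xi$ is anti-self-dual, $d\mathcal T\xi=d\xi$, and $\|\mathcal T\xi\|_{L^2}\le2\|\xi\|_{L^2}$.

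Let $\|\xi\|=\|\xi\|_{C^{1/2}}+v^{-1/2}\|\xi\|_{L^2}$. Lemma \ref{l:local}(1), applied at every point, gives $\|\mathcal T\xi\|\le C\|\xi\|$. For small $\eta_1,\eta_2$ we have
\[
\|F(\eta_1)-F(\eta_2)\|\le C(\|\eta_1\|+\|\eta_2\|)\|\eta_1-\eta_2\| .
\]
So for small $\nu$, the map $\eta\mapsto\mathcal T(E+F(\eta))$ is a contraction of a ball of radius $C\nu$. Its fixed point is the limit of the iterates of $0$, which gives the invariance. It satisfies $d\eta=dE+dF(\eta)$, so it is smooth by Lemma \ref{l:local}(2). By \eqref{e:F},
\[
d\Theta(\Phi+\eta)=d\Phi+d\eta-dF(\eta)=d(\Phi+E)=0 .\qedhere
\]
\end{proof}

\end{document}
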